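# Kinetic theory of magnetization transport in a one-dimensional spin system with long-range couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the high-temperature magnetization dynamics of an infinite spin chain under a double-quantum Hamiltonian with weak long-range couplings. With nearest-neighbor couplings $d$ alone, the dynamics are confined to the fermion bilinears, a Liouville space of dimension $O(N^2)$ for $N$ spins. We prove that next-nearest-neighbor couplings $\lambda d$ cause leakage out of this space on the timescale $1/(d\lambda^2)$, and we obtain the exact leakage law as $\lambda\to0$. On the same timescale the polarization profile obeys a linear Boltzmann equation with a gapped collision operator, so that ballistic transport gives way to exponential decay. The weight of many-fermion correlations falls off geometrically with their order. These results hold for arbitrarily large fixed values of $d\lambda^2t$.

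## 1. Introduction

Chains of nuclear spins allow transport to be followed in a nearly isolated many-body system, and they serve as models of quantum wires [1]. With nearest-neighbor (NN) couplings, the double-quantum (DQ) Hamiltonian of solid-state NMR maps onto free fermions [2, 3]. Ramanathan, Cappellaro, Viola and Cory [4] showed that the magnetization then travels ballistically within a Liouville space whose dimension is quadratic in the number of spins. Their measurements on fluorapatite (FAp) indicated that leakage from this space is slow, and they attributed the residual damping to longer-range couplings. Such couplings have been treated perturbatively [3] and simulated on short chains [5, 6]. A direct Duhamel estimate, however, justifies the NN model only for $dt\ll1/\lambda$, where $\lambda$ is the relative strength of the perturbation.

Weakly broken integrability has since been studied experimentally [7], and it is commonly described by Boltzmann equations with golden-rule rates [8]. In one dimension (1D) this description cannot be taken for granted, since the golden-rule quasiparticle decay rate generically diverges [9]. Deriving it from Hamiltonian dynamics is also difficult. Lukkarinen and Spohn [10] formulated the problem for equilibrium correlations and identified density correlations as considerably harder than one-fermion correlations. Madsen, Nam, Spohn and Tran [11] recently proved the predicted decay of the one-fermion correlation, in dimension at least four and for sufficiently small $\lambda^2t$. Long-time derivations are known for classical waves and hard spheres [12]. Convergence guarantees also exist for low-degree Majorana expansions of weakly interacting fermions [13].

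In this work, we derive the kinetic limit of the DQ chain on any finite interval of $\lambda^2t$. We approximate the entire deviation density operator in norm, which determines the leakage and the polarization profile and bounds the growth of correlations. To our knowledge, this is the first such derivation for an interacting quantum lattice system that reaches arbitrary kinetic times or yields the Boltzmann equation for a density correlation. Unlike [11], it is restricted to the high-temperature limit relevant to NMR.

Several of the tools are borrowed. We use the Fock-space representation of operators [14], a smoothing estimate of Kato type [15], and the renormalized propagators, crossing estimates and auxiliary damping of [16]. Our approximate solution resembles the replacement ansatz for the stochastic Burgers equation [17], and the kinetic picture of operator growth appears in [18]. These tools suffice here because, in the high-temperature limit, the fermions of Liouville space interact only by splitting or by meeting at least three at a time.

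## 2. Model and Results

We consider an infinite chain with

$$
\mathcal H_{\rm DQ}=\frac12\sum_{r\ge1}d_r\sum_j\left(\sigma^x_j\sigma^x_{j+r}-\sigma^y_j\sigma^y_{j+r}\right),\tag{1}
$$

where $d_1=d$, $d_2=\lambda d$, and $|d_r|\le d\,\lambda^{\log_2r}$ for $r\ge3$. This includes the power laws $d_r=d/r^s$, for which $\lambda=2^{-s}$. We set $2d=1$.

The deviation density operator evolves as $\rho(t)=e^{-iLt}\rho$, with $L=[\mathcal H_{\rm DQ},\,\cdot\,]$. The infinite-chain dynamics exist by the Lieb-Robinson bound [19]. They are unitary for the inner product $\langle X,Y\rangle=\mathrm{tr}(X^\dagger Y)$, where the trace is normalized.

For even $j$, define Majorana operators $\alpha_j=(\prod_{l<j}\sigma_l^z)\sigma_j^x$ and $\beta_j=(\prod_{l<j}\sigma_l^z)\sigma_j^y$. For odd $j$, interchange the two definitions. Let $\Pi_n$ project onto products of $n$ distinct Majorana operators. The restricted Liouville space of [4] lies in the range of $\Pi_2$. We take initial states

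$$
\rho=\sum_j(-1)^jg_j\sigma_j^z=-i\sum_jg_j\alpha_j\beta_j,\qquad\sum_j|g_j|^2=1.\tag{2}
$$

The *wave function* of $-i\sum F_{jl}\alpha_j\beta_l$ is $\sum F_{jl}e^{-ikj-ik'l}$. For (2) it equals $\hat g(p)$, with $p=k+k'$. We distinguish two classes of states.

- **Class I:** $\hat g$ is supported in $p_0\le|p|\le\pi$. The thermal state corresponds to $p=\pi$.
- **Class II:** $\hat g$ is supported in $|p|\le q_0\lambda^2$. These are slow modulations of the staggered magnetization, which the NN Hamiltonian conserves and transports.

All momentum integrals are normalized to unit measure, and $\int_K$ denotes the average over $k_1+k_2+k_3=K$ modulo $2\pi$. For four momenta with $k_1+k_2+k_3+k_4=\pi$, put

$$
\Omega=\sum_{i=1}^4\sin k_i,\qquad w_4=\cos(k_2+k_3)\left[\sin(k_1+k_2)-\sin(k_1+k_3)\right].
$$

Define $w_2$ and $w_3$ by cyclically permuting the labels $2,3,4$, and let $\mu=\frac23(w_2^2+w_3^2+w_4^2)$. With $k_4=-k$, the self-energy and decay rate are

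$$
\Sigma_\kappa(k)=\int_{k+\pi}\frac{\mu}{i\kappa-\Omega},\qquad\Sigma=\lim_{\kappa\downarrow0}\Sigma_\kappa,\qquad\Gamma=-\mathrm{Im}\,\Sigma .\tag{3}
$$

For $\sin k\ne0$ the limit exists, and

$$
\Gamma(k)=\frac4\pi\int_0^\pi d\theta\,\frac{\cos^22\theta\,\cos^2(k-\theta)}{\sin\theta}\sqrt{\left[1-\sin^2(k-\theta)\cot^2\theta\right]_+}\;.\tag{4}
$$

The collision operator $\mathcal C$ is the self-adjoint operator with quadratic form

$$
\langle f,\mathcal Cf\rangle=\frac{4\pi}3\int_{\sum k_i=\pi}\delta(\Omega)\,\bigl|w_2f(k_2)+w_3f(k_3)+w_4f(k_4)\bigr|^2 .\tag{5}
$$

**Theorem.** *There are absolute constants $\gamma_0,\Gamma_*>0$ such that $\gamma_0\le\Gamma\le\Gamma_*$ and $\gamma_0\le\mathcal C\le6\Gamma_*$. Fix any $\tau_0,p_0,q_0>0$, and let $t=\tau/\lambda^2$. The following hold as $\lambda\to0$, uniformly in $0\le\tau\le\tau_0$ and in $g$.*

*(i) In class I, $\Pi_2\rho(t)$ differs by $o(1)$ in norm from the operator with wave function*

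$$
\hat g(k+k')\,e^{-it(\sin k+\sin k')}\,e^{-i\tau[\Sigma(k)+\Sigma(k')]}.\tag{6}
$$

*(ii) In class II, the same holds with wave function $\hat g(p)f(\tau,p/\lambda^2,k)$, where $f(\tau,q,k)$ solves*

$$
\partial_\tau f+iq\cos k\,f=-\mathcal Cf,\qquad f|_{\tau=0}=1.\tag{7}
$$

*(iii) In both classes, for every fixed $m\ge1$,*

$$
\sum_{n>2m}\|\Pi_n\rho(t)\|^2\le\left(1-e^{-12\Gamma_*\tau}\right)^m+o(1).\tag{8}
$$

## 3. Theoretical Analysis and Interpretation

Throughout, $\lambda$ is small and $\ell=\ln(1/\lambda)$. Constants $c,C>0$ may depend on $\tau_0,p_0,q_0$.

### 3.1 Fermionic Model

Let $P_j=\alpha_j\alpha_{j+1}$ and $Q_j=\beta_j\beta_{j+1}$. For even $j$ we have $\sigma_j^x\sigma_{j+1}^x=-iQ_j$ and $\sigma_j^y\sigma_{j+1}^y=iP_j$. For odd $j$, $P$ and $Q$ are interchanged. A term of range $r$ is a product of $r$ such bonds, and hence of $2r$ distinct Majorana operators. In particular,

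$$
\mathcal H_{\rm DQ}=-\frac i4\sum_j(P_j+Q_j)+\frac\lambda4\sum_j(-1)^jP_j(Q_{j-1}+Q_{j+1})+\mathcal H',\tag{9}
$$

where $\mathcal H'$ contains the ranges $r\ge3$.

Majorana monomials are orthonormal, so we may regard them as the occupation-number basis of a fermionic Fock space with two species. Left multiplication by the Majorana operator with label $s$ becomes $e_s^\dagger+e_s$. The commutator of an even monomial with another monomial is twice their product if they share an odd number of factors, and is zero otherwise. Every term of $L$ therefore has an odd number of annihilation operators, and

$$
L=L_0+\lambda(A^\dagger+A)+L'.\tag{10}
$$

Here $L_0$ assigns energy $\sin k$ to each fermion, $A^\dagger$ splits one fermion into three, and $A$ recombines three into one. There is no two-body scattering term.

From (9),

$$
A^\dagger\alpha_j=-\tfrac12(-1)^j\left[\alpha_{j-1}(Q_{j-2}+Q_j)+\alpha_{j+1}(Q_{j-1}+Q_{j+1})\right].
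$$

We Fourier transform this and antisymmetrize in the two $\beta$ operators. An $\alpha$ fermion of momentum $k$ then becomes $\alpha\beta\beta$ with momenta $k_1+k_2+k_3=k+\pi$ and coefficient $-iw_4$. The coefficient for $\beta\to\beta\alpha\alpha$ is $+iw_4$.

The function $w_4$ changes sign under each of the exchanges

$$
k_2\leftrightarrow k_3,\qquad k_1\leftrightarrow k_4,\qquad(k_1,k_4)\leftrightarrow(k_2,k_3).\tag{11}
$$

Consequently $\mu$ is symmetric in all four momenta.

We need two operator bounds. A monomial of degree $n$ fails to commute with at most $Cnr$ terms of range $r$. Schur's test then bounds the range-$r$ part of $L$ by

$$
\|L^{(r)}\Pi_n\|\le Cnr^2|d_r|.\tag{12}
$$

Next, let $B$ be the sum of the even translates of a fixed normal-ordered monomial of degree $\deg B$, with at least three creation operators and at least one annihilation operator. We show in Appendix A that

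$$
\bigl\||z-L_0|^{-1/2}B\,\Pi_n\bigr\|\le C\ell\,n^{(\deg B)/2}\qquad(\mathrm{Im}\,z\ge\lambda^2).\tag{13}
$$

The operator $A^\dagger$ is a finite sum of such terms, each of degree four.

### 3.2 Decay Rates and Collision Operator

Appendix A proves (4) and the bounds

$$
0\le-\mathrm{Im}\,\Sigma_\kappa\le\Gamma_*,\qquad|\Sigma_\kappa|\le C\ln^2(2/\kappa)\qquad(0<\kappa\le1).\tag{14}
$$

It also shows that zero is a regular value of $\Omega$ when $\sin k\neq0$, so the limit in (3) exists. The divergence discussed in [9] is absent because the factor $(-1)^j$ in (9) moves the saddle points of $\Omega$ off the energy shell. Restricting (4) to $|\theta-\pi/2|\le\pi/8$ gives a uniform positive lower bound on $\Gamma$.

Now apply $A^\dagger$ to a pair with $p=0$ and wave function $f(k)$. After antisymmetrization, the $\beta\alpha\alpha\alpha$ component has weight $\frac23|\sum_{i=2}^4w_if(k_i)|^2$ at energy $\Omega$. Reversing all momenta shows that the $\alpha\beta\beta\beta$ component has the same weight at energy $-\Omega$. The principal-value parts therefore cancel, and at $p=0$

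$$
A(i\kappa-L_0)^{-1}A^\dagger=-i\,\mathcal C_\kappa,\tag{15}
$$

where $\mathcal C_\kappa\ge0$ is given by (5) with $\pi\delta(\Omega)$ replaced by $\kappa/(\kappa^2+\Omega^2)$. Explicitly,

$$
(\mathcal C_\kappa f)(k_4)=4\int_{\pi-k_4}\frac{\kappa\,w_4}{\kappa^2+\Omega^2}\sum_{i=2}^4w_if(k_i).
$$

Using $2|w_4w_i|\le w_4^2+w_i^2$ and (14), we find $\|\mathcal C_\kappa\|\le6\Gamma_*$ on $L^\infty$. By symmetry and interpolation, the same bound holds on $L^2$. For smooth $f$, $\mathcal C_\kappa f$ converges wherever $\sin k_4\ne0$. Hence $\mathcal C_\kappa\to\mathcal C$ strongly on $L^2$.

To prove the gap, average the integrand of (5) over the identity and the three double transpositions of the momenta. By (11), the squared amplitude becomes $\frac14|\mathsf X\mathbf f|^2$, where $\mathbf f=(f(k_1),\dots,f(k_4))$ and

$$
\mathsf X=\begin{pmatrix}0&w_2&w_3&w_4\\w_2&0&-w_4&-w_3\\w_3&-w_4&0&-w_2\\w_4&-w_3&-w_2&0\end{pmatrix}.
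$$

The eigenvectors of $\mathsf X$ are the permutations of $(-1,1,1,1)$, and its eigenvalues are minus its row sums. The addition formulas give

$$
|w_2+w_3+w_4|=4\prod_{2\le i<j\le4}\Bigl|\sin\frac{k_i-k_j}2\Bigr|,
$$

and the other rows give the same product for the other triples of momenta. The smallest absolute eigenvalue $\Lambda$ is thus positive whenever the four momenta are distinct. It follows that $\mathcal C$ is bounded below by multiplication by $\frac{4\pi}3\int_{\pi-k}\delta(\Omega)\Lambda^2$.

For every $k_4=k$, the shell $\Omega=0$ has a regular point with distinct momenta. If $\sin k\ne0$, take $(k_1,k_2,k_3)=(-k,0,\pi)$. Otherwise take $(k+\pi,\pi/2,-\pi/2)$. The implicit function theorem gives a positive lower bound near each $k$, and compactness gives $\mathcal C\ge\gamma_0>0$.

### 3.3 Evolution of Multi-spin Correlations

We construct an approximate solution in which fermions split repeatedly and recombination enters only through a self-energy. Set

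$$
\varepsilon=\lambda^{1/1000},\quad\xi=\varepsilon^{64},\quad\kappa=\xi^4,\quad M=\lceil\sqrt\ell\,\rceil,\quad\eta=(1+2q_0+12\Gamma_*)\lambda^2,\quad t_0=\tau_0/\lambda^2.
$$

We write $X\lesssim Y$ for $X\le\ell^{CM}Y$. The factor $\ell^{CM}$ grows more slowly than any power of $1/\lambda$.

On the sector with $2m+2$ fermions, let $\Sigma^{(m)}=\sum_i\Sigma_\kappa(k_i)$. The one exception is $m=0$ in class II, where we take $\Sigma^{(0)}=-i\mathcal C_\kappa$, acting on $k$ at fixed $p$. For $0\le m\le M$, define

$$
i\dot\phi_m=(L_0+\lambda^2\Sigma^{(m)})\phi_m+\lambda A^\dagger\phi_{m-1},\qquad\phi_m(0)=\delta_{m0}\,\rho,\qquad\phi_{-1}=0.\tag{16}
$$

The error made in sector $m$ is $R_m=\lambda^2\Sigma^{(m)}\phi_m-\lambda A\phi_{m+1}$. We measure it in the norm

$$
\|X\|_*^2=2\pi\eta\int_0^\infty e^{-2\eta t}\|X(t)\|^2dt=\eta\int dE\,\|\tilde X(E+i\eta)\|^2,
$$

where $\tilde X(z)=-i\int_0^\infty e^{izt}X(t)\,dt$. Since $\eta t_0$ is a constant,

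$$
\int_0^{t_0}\|X\|^2dt\le C\lambda^{-2}\|X\|_*^2,\qquad\int_0^{t_0}\|X\|\,dt\le C\lambda^{-2}\|X\|_*.\tag{17}
$$

The central estimate, proved in Appendix B, is

$$
\|\phi_m\|_*\lesssim1\quad(m\le M),\qquad\|R_m\|_*\lesssim\lambda^2\varepsilon^{1/2}\quad(m<M).\tag{18}
$$

This estimate controls the flow of weight between sectors. Let $J_m=-2\lambda^2\,\mathrm{Im}\langle\phi_m,\Sigma^{(m)}\phi_m\rangle$, so that $0\le J_m\le12\Gamma_*(m+1)\lambda^2\|\phi_m\|^2$. Equation (16) gives

$$
\frac d{dt}\|\phi_m\|^2=J_{m-1}-J_m-2\,\mathrm{Im}\langle R_{m-1},\phi_{m-1}\rangle .
$$

Put $Y_m=1-\sum_{j\le m}\|\phi_j\|^2$ and $Y_{-1}=1$. Then $\dot Y_m=J_m+u_m$, where (17) and (18) give $\int_0^{t_0}|u_m|\,dt\le\Delta$ for some $\Delta\lesssim\varepsilon^{1/2}$. Hence $Y_m\ge-\Delta$, and

$$
\dot Y_m\le12\Gamma_*(m+1)\lambda^2(Y_{m-1}-Y_m)+|u_m|.
$$

With $u_m=0$, the corresponding equalities are solved by $(1-e^{-12\Gamma_*\tau})^{m+1}$. Induction on $m$ therefore yields

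$$
Y_m\le(1-e^{-12\Gamma_*\tau})^{m+1}+(m+1)\Delta.\tag{19}
$$

Since $\|\phi_M\|^2=Y_{M-1}-Y_M$, we conclude that

$$
\sup_{t\le t_0}\|\phi_M(t)\|\le Ce^{-c\sqrt\ell}.\tag{20}
$$

The right-hand side is smaller than any inverse power of $\ell$, however large $\tau_0$ is. This is why no restriction to short kinetic times arises.

### 3.4 Higher Orders and Longer-range Couplings

Stopping at $m=M$ would leave the error $\lambda A^\dagger\phi_M$, which is too large. We instead continue the hierarchy to $M'=M+\lceil2\ell\rceil$ with stronger damping:

$$
i\dot\phi_m=(L_0-i\lambda^2\ell^8)\phi_m+\lambda A^\dagger\phi_{m-1},\qquad\phi_m(0)=0\qquad(M<m\le M').
$$

In the first of these equations we switch off the source after $t_0$, which changes nothing for $t\le t_0$.

All of these sectors have $n\le C\ell$ fermions. By (13), each step multiplies the norm $\|\cdot\|_*$ by at most $C\lambda\,(\lambda^2\ell^8)^{-1/2}\ell^3\le\frac12$. Equation (13) also bounds $A(z-L_0)^{-1}A^\dagger$ by $C\ell^6$.

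The new errors are $\lambda^2\Sigma^{(M)}\phi_M$, the terms $\lambda^2\ell^8\phi_m$ and $\lambda A\phi_m$ for $m>M$, and the final term $\lambda A^\dagger\phi_{M'}$. We use (20) and $2^{-(M'-M)}\le\lambda$. Restricted to $t\le t_0$, these errors have total $*$-norm at most $C\lambda^2\ell^8e^{-c\sqrt\ell}=o(\lambda^2)$.

It remains to account for $L'\phi$, where $\phi=\sum_{m\le M'}\phi_m$. We split $L'$ into three parts.

First, the ranges $r\ge5$ contribute $\lesssim\lambda^{\log_25}$ by (12), which is $o(\lambda^2)$.

Second, the terms with $r=3,4$ and a single creation operator have at least five annihilation operators, so they annihilate $\phi_0$. For $m\ge1$, (13) and (14) give $\||z-L_0|^{1/2}\tilde\phi_m\|_*\lesssim\lambda$. The adjoint of (13) then bounds their contribution by $\lesssim\lambda^{1+\log_23}=o(\lambda^2)$.

Third, the remaining terms $L'_+$ have at least three creation operators. We cancel them with a correction $\psi$ defined by

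$$
i\dot\psi=(L_0-i\lambda)\psi+L'_+\phi,\qquad\psi(0)=0.
$$

By (13), $\|\psi\|_*\lesssim\lambda^{\log_23-1/2}$. The error left over is $(i\lambda+L-L_0)\psi$, whose norm is $\lesssim\lambda^{\log_23+1/2}$ by (12). This is $o(\lambda^2)$ because $\log_23>3/2$. Moreover, (17) and the Cauchy-Schwarz inequality give

$$
\|\psi(t)\|\le\int_0^te^{-\lambda(t-s)}\|L'_+\phi(s)\|\,ds\lesssim\lambda^{\log_23-3/2}\qquad(t\le t_0).
$$

Thus $\phi+\psi$ solves the exact Liouville equation on $[0,t_0]$ up to an error of $*$-norm $o(\lambda^2)$. Unitarity, Duhamel's formula and (17) give

$$
\sup_{t\le t_0}\|\rho(t)-\phi(t)\|\to0.\tag{21}
$$

Statement (iii) follows from (19) and (21). Since $\Pi_2\phi=\phi_0$, statements (i) and (ii) follow on removing the regularization $\kappa$. In class I we use dominated convergence. In class II we use $\sin k+\sin(p-k)=p\cos k+O(p^2)$ and the bounded strong convergence $\mathcal C_\kappa\to\mathcal C$. The latter gives convergence of the solutions of (7), uniformly on compact sets of $(\tau,q)$. This completes the proof of the theorem.

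### 3.5 Magnetization Dynamics and Transport

The locally polarized state $\sigma_0^z$ lies in class I up to a component of squared norm $p_0/\pi$, which we may send to zero after $\lambda$. The thermal state $N^{-1/2}\sum_{j=1}^N\sigma_j^z$ concentrates at $p=\pi$ as $N\to\infty$. Using $\Gamma(\pi-k)=\Gamma(k)$ in (6), we obtain the leakage laws

$$
\|\Pi_2\rho_{\rm loc}(t)\|^2\to\left(\int_{-\pi}^{\pi}\frac{dk}{2\pi}\,e^{-2\Gamma(k)\tau}\right)^2,\qquad\|\Pi_2\rho_{\rm th}(t)\|^2\to\int_{-\pi}^{\pi}\frac{dk}{2\pi}\,e^{-4\Gamma(k)\tau}.\tag{22}
$$

The NN solution is therefore accurate in norm whenever $\lambda^2t\to0$, and it fails at every fixed $\tau>0$. A weaker form of confinement survives. By (8), for any given $\tau$ and accuracy, it suffices to keep monomials up to a degree that is independent of $\lambda$. On $N$ spins these span a space of dimension polynomial in $N$.

Because (ii) is uniform in $g$, it also determines the polarization profile:

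$$
\sum_j(-1)^je^{-i\lambda^2qj}\,\bigl\langle\sigma_j^z,e^{-iL\tau/\lambda^2}\sigma_0^z\bigr\rangle\;\to\;\bigl\langle1,e^{-\tau(iq\cos k+\mathcal C)}1\bigr\rangle.\tag{23}
$$

The left-hand side is continuous in $q$ by the Lieb-Robinson bound, so the convergence is uniform for $|q|\le q_0$.

Setting $\mathcal C=0$ would give the Bessel function $J_0(q\tau)$, which describes ballistic spreading. Collisions act locally in space, so the limiting profile stays within the cone of the NN velocity $2a_0d$, where $a_0$ is the lattice spacing. The gap bounds the modulus of the limit in (23) by $e^{-\gamma_0\tau}$ for every $q$. In this limit the polarization has no diffusive mode.

For FAp, $\lambda=1/8$ and $d=8.17\times10^3$ rad/s, so that $\tau=1$ corresponds to 3.9 ms. The oscillations of the thermal magnetization come from $k=\pm\pi/2$, where (4) gives $\Gamma\le56/(15\pi)$. Equation (6) then suggests a damping time of at least 1.6 ms, compatible with the oscillations seen up to about 1.5 ms in [4]. This comparison is only an extrapolation. Our error bounds are not effective at $\lambda=1/8$, and they do not resolve this particular signal, which itself vanishes in the kinetic limit.

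## 4. Summary

We have determined how weak long-range couplings modify the free-fermion dynamics of the DQ chain. The restricted Liouville space remains accurate until times of order $1/(d\lambda^2)$, and then loses weight according to (22). On this timescale many-fermion correlations have a geometric tail, and the polarization obeys the Boltzmann equation (7).

The results are asymptotic in $\lambda$ and concern the bulk of a single chain at high temperature. Chain ends, cross-chain couplings and times beyond the kinetic scale are not covered.

## Appendix A. Three-fermion phase space

**Density of states.** Write $k_1=K-2\theta$ and $k_{2,3}=\theta\pm y$, with $0<\theta<\pi$. Then

$$
\sum_{i=1}^3\sin k_i=\sin K+2\sin\theta\,[\cos y-\cos(K-\theta)].
$$

Put $\omega=E-\sin K$ and $x=\cos(K-\theta)+\omega/(2\sin\theta)$. Integrating over $y$ gives

$$
\nu_K(E)\equiv\int_K\sin^2y\;\delta\Bigl(E-\sum_{i=1}^3\sin k_i\Bigr)=\frac1{2\pi^2}\int_0^\pi\frac{d\theta}{\sin\theta}\sqrt{(1-x^2)_+}\,.
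$$

In these variables $w_4=2\cos2\theta\cos(K-\theta)\sin y$, and by symmetry $\mu$ may be replaced by $2w_4^2$ in (3). For $K=k+\pi$ and $E=\sin k$ we have $x=\sin(k-\theta)\cot\theta$. The same integration then gives (4).

The integrand of $\nu_K$ vanishes unless $\sin\theta\ge|\omega|/4$, and

$$
\sqrt{(1-x^2)_+}\le|\sin K|+\sin\theta+\sqrt{|\omega|/\sin\theta}.
$$

Therefore

$$
\nu_K(E)\le C\bigl[1+|\sin K|\ln(8/|\omega|)\bigr]\,\mathbf 1_{|\omega|\le4}.\tag{A.1}
$$

Splitting the energy integral at $|\omega|=\eta'$, we find for $0<\eta'\le1$

$$
\sup_{K,E}\int_K\frac{\sin^2y}{|E-\sum_{i=1}^3\sin k_i|+\eta'}\le C\ln^2(2/\eta').\tag{A.2}
$$

Both bounds also hold with the weight $\mu$, since $\mu\le C\sum_{i<j\le3}\sin^2\frac{k_i-k_j}2$. This proves the second part of (14).

For the first part, integrate (A.1) against $\kappa/(\kappa^2+\Omega^2)$, where $\omega=\Omega+2\sin k$. Where $|\omega|\ge|\sin k|$, the bracket in (A.1) is bounded. Where $|\omega|<|\sin k|$, the Lorentzian is at most $1/(2|\sin k|)$, so this region also contributes a bounded amount.

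**Proof of (13).** On $n$-fermion wave functions, $B$ acts on fixed tensor factors and is followed by the antisymmetrizing projection and a factor of at most $Cn^{(\deg B)/2}$. The projection commutes with $L_0$. Before projecting, the output is a plane wave in the created momenta, multiplied by a function of their sum and of the spectator momenta. The norm of this function is at most that of the input.

Among any three created fermions, two belong to the same species. Antisymmetrizing these two bounds the plane wave by $C|\sin y|$, where $2y$ is their relative momentum. Integrating over the three momenta at fixed sum and using (A.2) proves (13).

**Regularity of the energy shell.** Fix the parent momentum $k$. If $|\nabla\Omega|\le b^2$, the three velocities $\cos k_i$ agree up to $O(b^2)$, so $k_i=\pm k_j+O(b)$ for each pair.

If a minus sign occurs, then $\Omega=-2\sin k+O(b)$. Otherwise all three momenta equal some $\vartheta$ up to $O(b)$, with $3\vartheta=k+\pi$, and $\Omega=3\sin\vartheta+\sin3\vartheta+O(b)$. Since $|3\sin\vartheta+\sin3\vartheta|\ge2|\sin\vartheta|\ge\frac23|\sin k|$, both cases give

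$$
|\Omega|+C|\nabla\Omega|^{1/2}\ge\tfrac23|\sin k|.\tag{A.3}
$$

**Nearly equal velocities.** Let $h$ be a real trigonometric polynomial of bounded degree and bounded oscillation. Changing variables on each interval of monotonicity gives

$$
\int_{|h'|\ge b}\frac{dy}{|h(y)|+\eta}\le\frac{C\ell}b.\tag{A.4}
$$

Suppose $|\sin k|\ge\varepsilon$. Let $S$ be the set where $\cos k_i$ is within $2\xi$ of a prescribed number, or of $\cos k_j$, for some distinct $i,j\le3$. We claim that

$$
\int_{k+\pi}\frac{\mathbf 1_S}{|\Omega|+\eta}\le C\ell\varepsilon.\tag{A.5}
$$

The set $S$ lies within $C\xi^{1/2}$ of boundedly many circles $k_i=\mathrm{const}$ or $k_i=\pm k_j$. The part of $S$ with $|\Omega|>\xi^{1/4}$ therefore contributes at most $C\xi^{1/4}$.

On each circle, $\Omega$ is a trigonometric polynomial of degree at most two. It takes the value $-2\sin k$, because the circle contains a point where two momenta are opposite. Lagrange interpolation at five points shows that $|\Omega|\le C\xi^{1/4}$ only on boundedly many arcs of length at most $C(\xi^{1/4}/\varepsilon)^{1/4}$. The rest of $S$ is thus covered by boundedly many discs of this radius.

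On that remaining set, (A.3) shows that one of the two partial derivatives of $\Omega$ has modulus at least $c\varepsilon^2$. Applying (A.4) in that direction gives a contribution of at most $C\ell\,\xi^{1/16}\varepsilon^{-9/4}\le C\ell\varepsilon$. This proves (A.5).

## Appendix B. Recombination estimates

**Histories.** Write $A^\dagger=\sum W(s_1,s_2,s_3;s)\,e^\dagger_{s_1}e^\dagger_{s_2}e^\dagger_{s_3}e_s$, with $W$ antisymmetric in its first three arguments. In momentum space $W$ is smooth, and $6\sum|W|^2=\mu$, where the sum runs over the outgoing species.

Consider the Fock vector $\sum F(s_1,\dots,s_n)e^\dagger_{s_1}\cdots e^\dagger_{s_n}\mathbf 1$ built from an arbitrary tensor $F$. Its norm is at most $\sqrt{n!}\,\|F\|$. The operator $A^\dagger$ applies $W$ to each factor of $F$ in turn. The operator $A$ applies $\pm6W^\dagger$ to each triple of factors, with a plus sign when three consecutive factors are replaced in place.

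For $m\le M$, the transform $\tilde\phi_m(z)$ at $z=E+i\eta$ is therefore a sum over *histories*. A history starts with two lines and splits one line at each of $m$ ordered vertices. We call its final lines *leaves*. The number of histories, the number of species assignments and $\sqrt{(2m+2)!}$ are all $\lesssim1$, so we may estimate each term separately.

Let $E_j$ be the sum of $\sin k$ over the lines present just after vertex $j$. Let $\mathcal E_j$ be the corresponding sum of $\sin k+\lambda^2\Sigma_\kappa(k)$. Put $\Omega_j=E_j-E_{j-1}$ and $D_j=|E-E_j|+\eta$. The amplitude of a history satisfies

$$
F=\tilde\phi_0\prod_{j=1}^m\frac{\lambda W_j}{z-\mathcal E_j},\qquad|F|\lesssim\bar F_m\equiv\frac{|\hat g(p)|}{D_0}\prod_{j=1}^m\frac{\sqrt{\eta\mu_j}}{D_j}.\tag{B.1}
$$

Here we used $D_j\le C\ell^3|z-\mathcal E_j|$, which follows from (14). In class II the generator of $\phi_0$ has norm at most $\eta/2$ on $L^\infty(dk)$, so $|\tilde\phi_0|\le2|\hat g|/|z|\le C|\hat g|/D_0$.

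**Integral bounds.** We use as variables the two initial momenta and two momenta per vertex. Then

$$
\|\bar F_m\|_*^2=\int dE\int|\hat g|^2\prod_{j=0}^m\frac\eta{D_j^2}\prod_{j=1}^m\mu_j .
$$

For $m=0$ this is bounded directly. For $m\ge1$, use $\eta/D_j^2\le1/D_j$, integrate the vertices from last to first by (A.2), and finally integrate $1/D_0$ over $|E|\le1/\eta$. The region $|E|>1/\eta$, where every $D_j\ge|E|/2$, is negligible here and below. In this way we obtain

$$
\|\bar F_m\|_*^2\lesssim1,\qquad\|\sqrt{D_m}\,\bar F_m\|_*^2\lesssim\eta\quad(m\ge1),\qquad\|\sqrt{D_iD_j}\,\bar F_m\|_*^2\lesssim\eta^2\quad(i\ne j).\tag{B.2}
$$

The first bound proves the first part of (18). If any remaining factor $\eta/D_j^2$ is restricted to $D_j>\kappa$, these bounds gain a factor $\eta/\kappa$.

Write $v=\cos k$ for the velocity of a line. Let $\mathcal B$ be the set on which some line has $|\sin k|<\varepsilon$, or two distinct lines have $|v-v'|<2\xi$. In class II we omit the pair of initial lines from the second condition. We claim that

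$$
\|\mathbf 1_{\mathcal B}\sqrt{D_m}\,\bar F_m\|_*^2\lesssim\eta\varepsilon.\tag{B.3}
$$

Multiplying the inequalities $\eta(|\Omega_j|+\eta)\le2D_{j-1}D_j$ gives

$$
\frac1{D_m}\prod_{j=0}^{m-1}\frac\eta{D_j^2}\le\frac{2^m}{D_0}\prod_{j=1}^m\frac1{|\Omega_j|+\eta}.
$$

It therefore suffices to show that $\mathcal B$ has mass $\lesssim\varepsilon$ under the measure with density $|\hat g|^2\prod_j\mu_j/(|\Omega_j|+\eta)$.

Each vertex weight is symmetric in its four legs. By (A.2), its integral with any one leg fixed is at most $C\ell^2$. Each initial momentum is uniformly distributed at fixed $p$, so the momentum of every line has marginal density $\lesssim1$. The event $|\sin k|<\varepsilon$ thus has mass $\lesssim\varepsilon$.

Outside this event, consider a pair of lines other than the initial pair. We integrate out all vertices after the birth of the younger line and apply (A.5) at that birth. This gives mass $\lesssim\varepsilon$. For the initial pair in class I, $|v-v'|=2|\sin\frac p2\sin(k-\frac p2)|$, which gives mass $\lesssim\xi$. Summing over pairs proves (B.3).

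**Recombining triples.** Fix $1\le m\le M$ and a triple of leaves $T=\{a,b,c\}$. Up to a constant factor, its contribution to $A\tilde\phi_m$ is $\int_TW_T^*F$, where $\int_T$ varies $k_a,k_b,k_c$ at fixed sum. Call a contribution *negligible* if its squared $*$-norm is $\lesssim\eta\varepsilon$.

By the Cauchy-Schwarz inequality and (A.2), any function $G$ satisfies

$$
\Bigl|\int_TW_T^*G\Bigr|^2\le C\ell^2\int_TD_m|G|^2.\tag{B.4}
$$

Hence, by (B.3), any portion of the integral supported in $\mathcal B$ is negligible. Let $u$ be the last vertex at which a member of $T$ is born, and let "par" denote the line that splits there. There are four cases.

*Case 1: only one member, $a$, is born at $u$.* Use as variables $k_a$ and a parameter $y$ that shifts $k_b$ and $k_c$ oppositely. Then $\Omega_u$ is independent of $y$, and

$$
\partial_{k_a}\Omega_u=v_a-v_{\rm par},\qquad\partial_yE_u=\partial_yE_{u-1}=v_b-v_c.
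$$

The leaves $b$ and $c$ cannot both be initial lines, so both differences have modulus at least $2\xi$ outside $\mathcal B$. Also

$$
\frac1{D_uD_{u-1}}\le\frac1{|\Omega_u|+\eta}\Bigl(\frac1{D_u}+\frac1{D_{u-1}}\Bigr).
$$

Applying (A.4) first in $y$ and then in $k_a$ gives

$$
\int_T\frac{\mathbf 1_{\mathcal B^c}}{D_uD_{u-1}}\le C\ell^2\xi^{-2}.\tag{B.5}
$$

The Cauchy-Schwarz inequality and (B.2) bound the squared norm by $\lesssim\eta^2\xi^{-2}$, which is negligible.

*Case 2: exactly two members, $a$ and $b$, are born at $u=m$, excluding $m=1$ in class II.* Use $k_c$ and a parameter $y$ that shifts $k_a$ and $k_b$ oppositely. Now $E_{m-1}$ is independent of $y$, while $\partial_yE_m=v_a-v_b$ and $\partial_{k_c}E_{m-1}=v_c-v_{\rm par}$. The lines $c$ and par can be the initial pair only if $m=1$. Both differences therefore have modulus at least $2\xi$ outside $\mathcal B$. Thus (B.5) holds again, and the contribution is negligible.

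In the remaining cases $a$ and $b$ are born at $u$, and $y$ again shifts $k_a$ and $k_b$ oppositely. The only factors that depend on $y$ are $W_T$, $W_u$ and the denominators with $j\ge u$. These denominators depend on $y$ through the single function

$$
h(y)=\sin k_a+\sin k_b+\lambda^2[\Sigma_\kappa(k_a)+\Sigma_\kappa(k_b)].
$$

From (3), $|\partial_k^n\Sigma_\kappa|\le C\kappa^{-n-1}$ for $n=1,2$. Hence $h'=v_a-v_b+O(\lambda^2\kappa^{-2})$ and $h''=O(1)$.

Insert a smooth cutoff $\chi$, a function of $(v_a-v_b)/\xi$ that vanishes for $|v_a-v_b|\le\xi$ and equals one for $|v_a-v_b|\ge2\xi$. The part containing $1-\chi$ is supported in $\mathcal B$ and is negligible. On the support of $\chi$ we have $|h'|\ge\xi/2$.

*Case 3: at least two members are born at $u<m$.* Define

$$
\Theta(y)=\int_0^\infty ds\prod_{j=u}^m\frac1{z+is-\mathcal E_j},\qquad\text{so that}\qquad\partial_y\Theta=-ih'\prod_{j=u}^m\frac1{z-\mathcal E_j}.
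$$

All denominators have positive imaginary part, and $\int_0^\infty ds\,(D_u+s)^{-1}(D_m+s)^{-1}\le(D_uD_m)^{-1/2}$. Therefore

$$
|\Theta|\lesssim\sqrt{D_uD_m}\,\prod_{j=u}^mD_j^{-1}.
$$

Integrating by parts in $y$ produces the factor $\partial_y(\chi W_T^*W_u/h')=O(\xi^{-2})$. The integrand is then $\lesssim\xi^{-2}\sqrt{D_uD_m}\,\bar F_m$, with $\mu_u$ replaced by the indicator of $|v_a-v_b|\ge\xi$. We repeat the proof of (B.2), using (A.4) in place of (A.2) at vertex $u$. The squared norm is $\lesssim\eta^2\xi^{-5}$, which is negligible.

*Case 4: all three members are born at $u=m$, or $m=1$ in class II.* We show that the last denominator $x_0=z-\mathcal E_m$ may be replaced by $x_1=i\kappa-\Omega_m$ with negligible error. Note that $D_{m-1}$ is independent of $y$.

Where $D_{m-1}>\kappa$, the original term has squared norm $\lesssim\eta^2/\kappa$, by (B.4) and the remark after (B.2). The replaced integrand is $\lesssim\lambda\kappa^{-1}\bar F_{m-1}$, which gives squared norm $\lesssim\eta^2/\kappa^3$. Both are negligible.

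Where $D_{m-1}\le\kappa$, we have $D_m\le2|x_1|$. The replaced amplitude then also obeys (B.1), so its $1-\chi$ part is negligible. Moreover, $x_1-x_0$ and its $y$-derivative are $O(\kappa)$. With $x_s=(1-s)x_0+sx_1$,

$$
\frac1{x_0}-\frac1{x_1}=-\int_0^1ds\,\frac{x_1-x_0}{\partial_yx_s}\,\partial_y\frac1{x_s}.
$$

On the support of $\chi$ we have $|\partial_yx_s|\ge\xi/2$. We also have $|(1-s)(E-E_{m-1})-\Omega_m|+\eta\lesssim|x_s|$. Integration by parts and (A.4) therefore give

$$
\Bigl|\int dy\,\chi\,W_T^*W_m\Bigl(\frac1{x_0}-\frac1{x_1}\Bigr)\Bigr|\lesssim\kappa\xi^{-3}=\xi .
$$

The resulting error has norm $\lesssim\lambda\xi\|\bar F_{m-1}\|_*$ and is negligible.

**The surviving terms.** Only the replaced terms of Case 4 remain. When line $i$ splits and its three daughters recombine, they multiply the preceding amplitude by

$$
\lambda\int_{k_i+\pi}\frac{6\sum|W|^2}{i\kappa-\Omega}=\lambda\Sigma_\kappa(k_i).
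$$

The species of the line is unchanged, because the parity of each species is conserved. Summing over $i$ and over histories gives $\lambda\Sigma^{(m-1)}\tilde\phi_{m-1}$.

For $m=1$ in class II, every triple falls under Case 4. Here $E_0=O(\lambda^2)$ and $p=O(\lambda^2)$. The regularized kernels have derivatives of size $O(\kappa^{-2})$, so setting $E_0$ and $p$ to zero changes the operator by $O(\lambda^2\kappa^{-2})$ in norm. By (15), the sum is then $-i\lambda\,\mathcal C_\kappa\tilde\phi_0$ up to a negligible error.

In all cases $\|A\phi_m-\lambda\Sigma^{(m-1)}\phi_{m-1}\|_*\lesssim\lambda\varepsilon^{1/2}$, which proves (18).

## References

[1] Bose S 2003 *Phys. Rev. Lett.* **91** 207901

[2] Lieb E, Schultz T and Mattis D 1961 *Ann. Phys.* **16** 407

[3] Fel'dman E B and Lacelle S 1997 *J. Chem. Phys.* **107** 7067

[4] Ramanathan C, Cappellaro P, Viola L and Cory D G 2011 Experimental characterization of coherent magnetization transport in a one-dimensional spin system, arXiv:1102.3400

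[5] Zhang W *et al* 2009 *Phys. Rev. A* **80** 052323, arXiv:0906.2434

[6] Rufeil-Fiori E, Sánchez C M, Oliva F Y, Pastawski H M and Levstein P R 2009 *Phys. Rev. A* **79** 032324, arXiv:0810.1722

[7] Chen C *et al* 2026 Observing weakly broken conservation laws in a dipolar Rydberg quantum spin chain, arXiv:2602.02251

[8] Friedman A J, Gopalakrishnan S and Vasseur R 2020 *Phys. Rev. B* **101** 180302; Durnin J, Bhaseen M J and Doyon B 2021 *Phys. Rev. Lett.* **127** 130601

[9] Young T, Lloyd J and von Keyserlingk C 2025 Breakdown of Fermi's golden rule in 1d systems at non-zero temperature, arXiv:2508.00254

[10] Lukkarinen J and Spohn H 2009 *J. Stat. Phys.* **134** 1133, arXiv:0807.5072

[11] Madsen P S, Nam P T, Spohn H and Tran M-B 2026 On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499

[12] Deng Y and Hani Z 2023 arXiv:2311.10082; Deng Y, Hani Z and Ma X 2024 arXiv:2408.07818

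[13] Facelli G, Fawzi H and Fawzi O 2026 Fast convergence of Majorana propagation for weakly interacting fermions, arXiv:2601.05226

[14] Prosen T 2008 *New J. Phys.* **10** 043026

[15] Kato T 1966 *Math. Ann.* **162** 258; Iorio R J and O'Carroll M 1972 *Commun. Math. Phys.* **27** 137

[16] Erdős L and Yau H-T 2000 *Commun. Pure Appl. Math.* **53** 667; Erdős L, Salmhofer M and Yau H-T 2008 *Acta Math.* **200** 211; Lukkarinen J and Spohn H 2011 *Invent. Math.* **183** 79

[17] Cannizzaro G, Gubinelli M and Toninelli F 2024 *Commun. Math. Phys.* **405** 89

[18] Aleiner I L, Faoro L and Ioffe L B 2016 *Ann. Phys.* **375** 378

[19] Nachtergaele B, Ogata Y and Sims R 2006 *J. Stat. Phys.* **124** 1
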